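\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}
\newtheorem*{theorem*}{Theorem}

\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\HN}{\mathcal P_N}
\newcommand{\Od}{\mathcal O}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\pv}{p.v.}

\title[Principal values of odd singular integrals]{Principal values of general odd singular integrals, integer dimension and rectifiability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be any non zero smooth odd kernel in $\R^m$, homogeneous of degree $-s$, and let $0<H^s(E)<\infty$. We find finitely many rotations of $K$, independent of $E$, whose principal values exist $H^s$-almost everywhere on $E$ if and only if $s$ is an integer and $E$ is rectifiable. If $K$ is real analytic, and $s$ is not an integer or $E$ is purely unrectifiable, then almost every single rotation of $K$ has divergent principal values almost everywhere on $E$. No positivity or ellipticity of $K$ and no lower density of $E$ are assumed. In particular, the principal values of the Riesz transforms of any given odd order characterize rectifiability in all dimensions and codimensions.
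\end{abstract}

\maketitle

\section{Introduction}

Let $m\geq2$ and $0<s<m$, and let $\Od$ be the space of odd real $C^\infty$ functions on the sphere $S^{m-1}$, with its usual topology. For $\Omega\in\Od$ and a finite Radon measure $\mu$ in $\R^m$ we set
$$K_\Omega(x)=\frac{\Omega(x/|x|)}{|x|^s},\qquad
T_{\Omega,\e}\mu(x)=\int_{|x-y|>\e}K_\Omega(x-y)\,d\mu(y).$$
The limit of $T_{\Omega,\e}\mu(x)$ as $\e\to0$ is called the principal value. We write
$$\theta^{s,*}_\mu(x)=\limsup_{r\to0}\frac{\mu(B(x,r))}{r^s}$$
for the upper density, and $H^s$ for Hausdorff measure. When $s$ is an integer, a set is $s$-rectifiable if countably many $s$-dimensional Lipschitz graphs cover $H^s$-almost all of it.

Let $\HN$ be the space of homogeneous harmonic polynomials of degree $N$ in $\R^m$. The kernels $K_P(x)=P(x)/|x|^{s+N}$, $P\in\HN$, are the $s$-Riesz kernels of order $N$. For $N=1$ they are the components of $x/|x|^{s+1}$. Our main theorem concerns these kernels and all the kernels near them.

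\begin{theorem}\label{main}
Let $0<s<m$, let $N$ be odd, and let $P_1,\dots,P_M$ be a basis of $\HN$. There are neighbourhoods $\mathcal U_i$ of $P_i$ in $\Od$ with the following property. Let $\mu$ be a finite Radon measure in $\R^m$ and let $E$ be a set with $\mu(E)>0$. Suppose that for every $x\in E$ we have $0<\theta_\mu^{s,*}(x)<\infty$, and that
$$\lim_{\e\to0}T_{\Omega_i,\e}\mu(x),\qquad i=1,\dots,M,$$
exist for some $\Omega_i\in\mathcal U_i$, which may depend on $x$. Then $s\in\mathbb Z$ and $E$ is $s$-rectifiable.
\end{theorem}

The freedom to perturb the kernels leads to results for an arbitrary $\Omega$. In the next three statements $E\subset\R^m$ is $H^s$-measurable, $0<H^s(E)<\infty$, and $\mu=H^s_{|E}$. Thus $0<\theta_\mu^{s,*}<\infty$ holds $\mu$-a.e.

\begin{corollary}\label{finite}
Let $\Omega\in\Od$ be non zero. There are rotations $g_1,\dots,g_q\in SO(m)$, depending only on $\Omega$ and $s$, such that the limits
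$$\lim_{\e\to0}T_{\Omega\circ g_i,\e}\mu(x),\qquad i=1,\dots,q,$$
exist for $H^s$-almost every $x\in E$ if and only if $s\in\mathbb Z$ and $E$ is $s$-rectifiable.
\end{corollary}

For analytic kernels one rotation chosen at random suffices, much as one projection does in the Besicovitch--Federer theorem.

\begin{corollary}\label{analytic}
Let $\Omega\in\Od$ be non zero and real analytic. Suppose that $s\notin\mathbb Z$, or that $E$ is purely $s$-unrectifiable. Then for $H^s$-almost every $x\in E$ the set
$$\bigl\{g\in SO(m):\ \lim_{\e\to0}T_{\Omega\circ g,\e}\mu(x)\text{ exists}\bigr\}$$
lies in the zero set of a non zero real analytic function on $SO(m)$; so it is finite if $m=2$. In particular, for almost every $g$ the principal value of $\Omega\circ g$ exists only on an $H^s$-null subset of $E$.
\end{corollary}

Let us describe the earlier work. The case $N=1$, $\Omega_i=P_i$, of theorem \ref{main} was proved by Mattila and Preiss \cite{MP} for measures of positive lower density. That assumption was removed by Tolsa \cite{T1} for integer $s$, and by Ruiz de Villa and Tolsa \cite{RT}, whose paper is our starting point, for non integer $s$. In the plane with $s=1$, the kernels of order $N$ are the real and imaginary parts of $z^N/|z|^{N+1}$. For them Huovinen \cite{H1} obtained rectifiability under positive lower density, and Jaye and Merch\'an \cite{JM2} obtained it in general; see also \cite{JM1}. Some other kernels with $s=1$ can be treated by the curvature method \cite{CMPT}. To our knowledge, theorem \ref{main} is new for $N\geq3$ and $m\geq3$, even when $\Omega_i=P_i$.

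On rectifiable sets the principal values of all the kernels $K_\Omega$, $\Omega\in\Od$, exist almost everywhere (see \cite{Mas}). Hence the characterization given in \cite{RT} for $N=1$ holds for every odd order.

\begin{theorem*}
Let $N$ be odd. The limits
$$\lim_{\e\to0}\int_{|x-y|>\e}\frac{P(x-y)}{|x-y|^{s+N}}\,dH^s_{|E}(y),\qquad P\in\HN,$$
exist for $H^s$-almost every $x\in E$ if and only if $s\in\mathbb Z$ and $E$ is $s$-rectifiable.
\end{theorem*}

These results are sharp in three respects. First, rotations are needed. Every $\Omega\in\Od$ vanishes at some pair $\pm\theta$, and then $T_{\Omega,\e}\mu=0$ on any Cantor set in the line $\R\theta$; for an example with $s=1$ see \cite{H2}. Second, the same Cantor sets show that corollary \ref{analytic} fails for a smooth $\Omega$ which vanishes near $\pm\theta$. Third, convergence cannot be weakened to
\begin{equation}\label{sup}
\sup_{\e>0}|T_{\Omega,\e}\mu(x)|<\infty.
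\end{equation}
Indeed, Jaye and Nazarov \cite{JN} constructed a purely unrectifiable planar measure with $s=1$ for which the transforms of order $3$ are bounded in $L^2$.

For $N=1$ and non integer $s$, the question whether \eqref{sup} suffices was left open in \cite{RT}. The answer is yes if the lower density is positive \cite{V}, if $s<1$ \cite{P}, and if $s>m-1$ \cite{ENV}. We do not settle that question. For integer $s$, see \cite{NTV} in codimension one and the preprint \cite{OA} on Ahlfors regular measures in higher codimension.

The proof of theorem \ref{main} has two parts. As in \cite{MP}, \cite{H1} and \cite{JM1}, blowing up gives a measure which is symmetric for the kernels. As in Kirchheim and Preiss \cite{KP}, Gaussians show that it lives on an analytic variety. The main new point is that harmonic polynomials have arbitrary Cauchy data on every hyperplane. This forces a piece of the variety to be a $k$-plane, and a Liouville theorem along that plane gives $k=s$. In the second part we start from a flat ball and build a Lipschitz graph by a stopping time argument. Here we follow the strategy of L\'eger \cite{L} and Tolsa \cite{T1}, shortened by compactness.

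\section{Main tools}

The odd integer $N$ and the basis $P_1,\dots,P_M$ are fixed. The constants in $\lesssim$ and $\approx$ depend only on these and on $m,s$, while those in $O(\cdot)$ may depend on the measure considered. We put
$$\mu_{x,r}(A)=r^{-s}\mu(x+rA).$$
For $\psi\in C_c^1(0,\infty)$ let
\begin{equation}\label{smooth}
T_\Omega^\psi\mu(x)=\int K_\Omega(x-y)\,\psi(|x-y|)\,d\mu(y)=\int_0^\infty\psi'(t)\,T_{\Omega,t}\mu(x)\,dt,
\end{equation}
and let $\Psi(r)$ be the set of $\psi\in C_c^1(0,r)$ with $\int|\psi'|\leq2$.

Let $Y_1,Y_2,\dots$ be an orthogonal basis of the odd spherical harmonics, listed by increasing degree and normalized by $\|Y_l\|_{C^2}=1$. If $\Omega=\sum a_lY_l$, we set $\|\Omega\|_*=\sup_l l^4|a_l|$. This norm is continuous on $\Od$, because the coefficients of a smooth function decay rapidly. We will prove theorem \ref{main} with
\begin{equation}\label{nbhd}
\mathcal U_i=\{\Omega\in\Od:\|\Omega-P_i\|_*<\delta\}
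\end{equation}
and $\delta$ small.

Denote by $E(\mu,\delta)$ the set of points $x$ with $0<\theta^{s,*}_\mu(x)<\infty$ for which there is $r>0$ such that
$$|T_{P_i}^\psi\mu(x)|\leq\delta\,\theta^{s,*}_\mu(x)+\delta\sum_l l^{-4}|T^\psi_{Y_l}\mu(x)|
\quad\text{for all $i$ and all }\psi\in\Psi(r).$$
This is a Borel set, since it is enough to test countably many $r$ and $\psi$. If the principal value of $\Omega_i$ exists at $x$, then \eqref{smooth} shows that $\sup_{\psi\in\Psi(r)}|T^\psi_{\Omega_i}\mu(x)|\to0$ as $r\to0$. Expanding $P_i-\Omega_i$ in the $Y_l$, we see that the set $E$ of theorem \ref{main} is contained in $E(\mu,\delta)$.

Consider Radon measures $\mu_j$ and compact sets $F_j'\subset F_j$ with $0\in F_j'$. We call $(\mu_j,F_j,F_j')$ an \emph{admissible sequence} if there are $C_0$ and $\delta_j\to0$ such that, for $0<r\leq1/\delta_j$, $\psi\in\Psi(1/\delta_j)$ and all $i$,
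\begin{align}
\mu_j(B(x,r))&\leq C_0r^s &&\text{if }x\in F_j,\label{ad1}\\
|T_{P_i}^\psi\mu_j(x)|&\leq\delta_j\Bigl(1+\sum_l l^{-4}|T^\psi_{Y_l}\mu_j(x)|\Bigr) &&\text{if }x\in F_j,\label{ad2}\\
\mu_j(B(x,r)\setminus F_j)&\leq\delta_jr^s &&\text{if }x\in F_j'.\label{ad3}
\end{align}
If $x_j\in F_j'$ and the numbers $t_j>0$ are bounded, then $(\mu_j)_{x_j,t_j}$, with the sets rescaled in the same way, is again admissible.

\begin{lemma}\label{extract}
Let $\delta_j\to0$, let $\mu^j$ be finite Radon measures, and let $E_j\subset E(\mu^j,\delta_j)$ be Borel sets with $\mu^j(E_j)>0$. After translating, dilating and multiplying each $\mu^j$ by a constant, we obtain an admissible sequence $(\mu_j,F_j,F_j')$ such that $F_j$ lies in the image of $E_j$, $\mu_j(B(0,1))\geq1/2$, and
\begin{equation}\label{full}
\mu_j(B(0,R)\setminus F_j')\to0\qquad\text{for every }R>0.
\end{equation}
\end{lemma}

\begin{proof}
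Fix $j$ and drop it from the notation. Multiply $\mu$ by a constant so that $1\leq\theta_\mu^{s,*}\leq2$ on a part of $E$ of positive measure. This part contains a compact set $F$ of positive measure on which, for some $r_0>0$, \eqref{ad1} holds for $r\leq r_0$ with $C_0=3$, and \eqref{ad2} holds for $\psi\in\Psi(r_0)$ with constant $2\delta$. By the differentiation theorem and Egorov's theorem, after decreasing $r_0$, \eqref{ad3} holds for $r\leq r_0$ on a compact set $F'\subset F$ of positive measure. Let $x_0\in F'$ be a $\mu$-density point of $F'$. Choose $r<\delta r_0$ such that
$$\mu(B(x_0,r))\geq r^s/2,\qquad\mu(B(x_0,r/\delta)\setminus F')\leq\delta r^s,$$
and take $\mu_{x_0,r}$.
\end{proof}

For a Radon measure $\nu$, let $Z(\nu)$ be the set of points $z$ such that $T_P^\psi\nu(z)=0$ for all $P\in\HN$ and $\psi\in C^1_c(0,\infty)$. We call $\nu$ \emph{symmetric} if $\supp\nu\subset Z(\nu)$ and $\sup_{x,r}\nu(B(x,r))/r^s<\infty$. For such a measure, by the uniqueness of the Laplace transform, $Z(\nu)$ is the common zero set of the real analytic functions
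\begin{equation}\label{gauss}
\int P(z-y)\,e^{-t|z-y|^2}d\nu(y)=(-2t)^{-N}P(\partial)\bigl(\nu*e^{-t|\cdot|^2}\bigr)(z),
\end{equation}
where $P\in\HN$ and $t>0$. The equality in \eqref{gauss} is Hecke's identity.

\begin{lemma}\label{limit}
Every admissible sequence has a subsequence along which $\mu_j$ converges weakly. The limit $\nu$ is symmetric, and $z\in Z(\nu)$ whenever $z_j\in F_j$ and $z_j\to z$.
\end{lemma}

\begin{proof}
Compactness follows from \eqref{ad1} at $x=0$. For fixed $\psi$, the numbers $T^\psi_{Y_l}\mu_j(z_j)$ are bounded uniformly in $l$ and in large $j$, by \eqref{ad1}. So \eqref{ad2} gives $T^\psi_{P_i}\nu(z)=0$. By \eqref{ad3}, every $z\in\supp\nu$ is a limit of points of $F_j$. Hence $z\in Z(\nu)$ and $\nu(B(z,r))\leq C_0r^s$ for all $r$.
\end{proof}

Our kernels have no useful sign, and the following observation replaces it.

\begin{lemma}\label{cauchy}
Let $V$ be a proper subspace of $\R^m$ and $Q$ a homogeneous polynomial of degree $N$. There is $P\in\HN$ with $P=Q$ and $\nabla P=\nabla Q$ on $V$.
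\end{lemma}

\begin{proof}
Assume that $V\subset\{x_m=0\}$, and write $x=(x',x_m)$. Let $p_0=Q(\cdot,0)$, $p_1=\partial_mQ(\cdot,0)$ and $p_{i+2}=-\Delta p_i/((i+1)(i+2))$. Take $P=\sum_ix_m^i\,p_i(x')$.
\end{proof}

\begin{lemma}\label{local}
Let $N\geq3$ and let $\nu$ be symmetric. Let $U$ be open and let $\Sigma$ be a connected smooth $k$-dimensional submanifold, closed in $U$, with $0<k<m$. Suppose that
$$\emptyset\neq U\cap\supp\nu\subset\Sigma\subset Z(\nu).$$
Then $\Sigma$ lies in an affine $k$-plane and $\nu_{|U}=c\,H^k_{|\Sigma}$ for some $c>0$.
\end{lemma}

\begin{proof}
Fix a non zero $\vp\in C_c^\infty(0,1)$ with $\vp\geq0$. For $P\in\HN$, $f\in C_c^\infty(\Sigma)$ and $z\in\Sigma$, set
$$S_rf(z)=r^{-k-N-1}\int_\Sigma P(y-z)\,\vp(|y-z|/r)\,f(y)\,dH^k(y).$$
Since $\Sigma\subset Z(\nu)$, Fubini's theorem gives $\int S_rf\,d\nu=0$ for small $r$.

Let $V_z$ be the tangent space and $h_z$ the second fundamental form of $\Sigma$ at $z$. Write the points of $\Sigma$ near $z$ as
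$$y=z+rv+\tfrac12r^2h_z(v,v)+O(r^3),\qquad v\in V_z.$$
Then $|y-z|/r=|v|+O(r^2)$ and $dH^k=r^k(1+O(r^2))\,dv$. The term of order $1/r$ in $S_rf$ vanishes because $P$ is odd. So $S_rf$ converges uniformly to
$$\mathcal D_Pf(z)=J_z\bigl(\nabla f(z),f(z)h_z\bigr)(P),$$
where, for $u\in V_z$ and a symmetric bilinear map $h:V_z\times V_z\to V_z^\perp$,
$$J_z(u,h)(P)=\int_{V_z}\Bigl[P(v)\,u\cdot v+\tfrac12\nabla P(v)\cdot h(v,v)\Bigr]\vp(|v|)\,dv.$$
The operators $S_r$ are antisymmetric in $L^2(H^k_{|\Sigma})$, and hence so is the differential operator $\mathcal D_P$. Thus the identities $\int\mathcal D_Pf\,d\nu=0$ say that $\mathcal D_P\nu=0$ as a distribution on $\Sigma$, for every $P$. That is,
\begin{equation}\label{system}
J(\nabla\nu,\nu h)=0.
\end{equation}

The linear map $J_z$, with values in the dual of $\HN$, is injective. Indeed, given $(u,h)\neq0$, let $\Pi$ be the orthogonal projection onto $V_z$, and apply lemma \ref{cauchy} to $V_z$ and
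$$Q(x)=|x|^{N-1}\,u\cdot x+|x|^{N-3}\,x\cdot h(\Pi x,\Pi x).$$
For the resulting $P$,
$$J_z(u,h)(P)=\int_{V_z}\Bigl[|v|^{N-1}(u\cdot v)^2+\tfrac12|v|^{N-3}|h(v,v)|^2\Bigr]\vp(|v|)\,dv>0.$$
So $J_z$ has a left inverse which is smooth in $z$. Applying it to \eqref{system} we get $\nabla\nu=0$ and $\nu h=0$. The first equation gives $\nu_{|U}=c\,H^k_{|\Sigma}$, and then the second gives $h\equiv0$.
\end{proof}

The next lemma is the step which excludes non integer dimensions.

\begin{lemma}\label{key}
Let $\nu\neq0$ be symmetric. Then $s\in\mathbb Z$, and in some ball centered on $\supp\nu$ we have $\nu=c\,H^s_{|L}$, where $L$ is an affine $s$-plane and $c>0$. If $N=1$, this equality holds in all of $\R^m$.
\end{lemma}

\begin{proof}
Suppose first that $N\geq3$. Let $k$ be the least integer for which there are an open set $U$ and a connected real analytic $k$-dimensional submanifold $\Sigma$, closed in $U$, with $\emptyset\neq U\cap\supp\nu\subset\Sigma$. The growth of $\nu$ implies $k\geq s$.

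Every analytic function $f$ on $\Sigma$ which vanishes on $U\cap\supp\nu$ vanishes identically. Otherwise, in a chart meeting $\supp\nu$, some partial derivative of $f$ would vanish on $\supp\nu$ and have non zero gradient at a point of $\supp\nu$. This contradicts the minimality of $k$. By \eqref{gauss} we deduce that $\Sigma\subset Z(\nu)$. If $k<m$, lemma \ref{local} shows that $\nu_{|U}=c\,H^k_{|\Sigma}$ and that $\Sigma$ is open in an affine $k$-plane $L$. If $k=m$, put $L=\R^m$. In both cases $L\subset Z(\nu)$, by analyticity.

It remains to show that $k\leq s$. Assume that $0\in L$, and let $u=\nu*e^{-|\cdot|^2}$. This function is positive and bounded, and the growth of $\nu$ gives, as $R\to\infty$,
\begin{equation}\label{growth}
\int_{L\cap B(0,R)}u\,dH^k=O(R^s),\qquad\int_{B(0,R)}u\,dx=O(R^s).
\end{equation}

(a) Let $k\geq2$. Consider the $P\in\HN$ which depend only on the coordinates of $L$. By \eqref{gauss}, $P(\partial)(u_{|L})=0$ for each of them. They have no common zero in $L\setminus\{0\}$, since they include $\operatorname{Re}(x\cdot e+i\,x\cdot e')^N$ for all orthonormal $e,e'\in L$. So the Fourier transform of $u_{|L}$ is supported at the origin, and $u_{|L}$ is a positive constant. Now \eqref{growth} gives $k\leq s$.

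(b) Let $k=1$, let $L$ be the $x_1$-axis, and suppose that $s<1$. Let $\bar u$ be the average of $u$ over the orthogonal maps which fix $L$ pointwise. Let $P\in\HN$ be the zonal harmonic with axis $L$, and put $f=P(\partial)\bar u$. By \eqref{gauss}, $e^{t\Delta}f$ vanishes on $L$ for all $t\geq0$. Hence $\Delta^if$, and so $(\Delta-\partial_1^2)^if$, vanish on $L$ for every $i\geq0$. Near $L$ the analytic function $f$ is a power series in $x_2^2+\dots+x_m^2$ with coefficients depending on $x_1$. It follows that $f=0$.

Thus the Fourier transform of $\bar u$ is supported on $\{P=0\}$, a finite union of circular cones. We conclude by an argument of Agmon and H\"ormander \cite{AH}. Mollify this Fourier transform at scale $\e$. By \eqref{growth}, $\int_{B(0,R)}\bar u^2=O(R^s)$, so the mollified function has $L^2$ norm $O(\e^{-s/2})$. Its support meets any fixed ball in a set of volume $O(\e)$. Its $L^1$ norm in that ball is therefore $O(\e^{(1-s)/2})$, which tends to $0$. So $\bar u=0$, which is absurd.

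Finally let $N=1$. Here we linearize at large scales, in the spirit of \cite{MP} and \cite{RT}. Assume that $0\in\supp\nu$, and let $L$ be the span of $\supp\nu$, of dimension $k\geq s$. Set $I(t)=\int e^{-t|y|^2}d\nu$ and $dp_t=I(t)^{-1}e^{-t|y|^2}d\nu$. For $x\in\supp\nu$ we have
\begin{equation}\label{tilt}
\int(y-x)\,e^{2t\,x\cdot y}\,dp_t(y)=0,
\end{equation}
and in particular $\int y\,dp_t=0$. Let $t\to0$. Since $I(t)$ is bounded below, splitting at $|y|^2=Ct^{-1}\log(1/t)$ with $C$ large gives
$$\int(1+|y|)^3e^{2t|x||y|}\,dp_t=O\bigl((t^{-1}\log(1/t))^{3/2}\bigr).$$
Expanding the exponential in \eqref{tilt}, we obtain $2t\int(x\cdot y)\,y\,dp_t\to x$. By linearity this holds for all $x\in L$. Taking the trace, $-2tI'(t)/I(t)\to k$. As $I(t)=O(t^{-s/2})$, we get $k=s$. So $\nu\ll H^k_{|L}$, and by analyticity $L\subset Z(\nu)$. Then $\nu*e^{-t|\cdot|^2}$ is constant on $L$ for each $t$, and $\nu=c\,H^k_{|L}$.
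\end{proof}

\begin{remark}
For $N\geq3$ a symmetric measure need not be globally flat. Three lines through a point of the plane, at equal angles, give an example with $N=3$; see \cite{H1} and \cite{JM2}. This is why the following lemma is needed.
\end{remark}

In the rest of this section $s=n$ is an integer. We identify $\R^n$ with $\R^n\times\{0\}$, and denote by $\pi,\pi^\perp$ the projections onto $\R^n$ and $\R^{m-n}$. Balls in $\R^n$ are written $B^n(w,r)$, and $B^n_r=B^n(0,r)$. Let $\sigma$ be Lebesgue measure on $\R^n$, and
$$\alpha(\nu)=\sup\Bigl\{\Bigl|\int f\,d(\nu-\sigma)\Bigr|:\ \supp f\subset\overline B(0,1),\ \Lip f\leq1\Bigr\}.$$

\begin{lemma}\label{gap}
There is $a_0>0$, depending only on $m,n,N$, with the following property. Let $\nu$ be symmetric, with $0\in Z(\nu)$ and $\alpha(\nu_{0,t})\leq a_0$ for all $t\geq1$. Then $Z(\nu)$ is the graph of a linear map $A:\R^n\to\R^{m-n}$, the measure $\nu$ is the image of $c\,\sigma$ under $w\mapsto(w,Aw)$ for some $c>0$, and
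$$|c-1|+|\nabla A|\approx\alpha(\nu).$$
\end{lemma}

\begin{proof}
We first show that $\nu$ is a multiple of $H^n$ on a plane. By lemma \ref{key} we may assume that $N\geq3$. For $n<i\leq m$, lemma \ref{cauchy} gives $Q_i\in\HN$ which agrees with $x_i|x|^{N-1}$ to first order on $\R^n$. Let
$$\Phi_\nu(z)=\Bigl(\int Q_i(z-y)\,e^{-|z-y|^2}d\nu(y)\Bigr)_{n<i\leq m}.$$
Then $\Phi_\sigma(z)=c_0\,\pi^\perp z+O(|\pi^\perp z|^2)$ with $c_0>0$. A dyadic partition of unity and the hypothesis give $\|\Phi_\nu-\Phi_\sigma\|_{C^1(B(0,1))}\lesssim a_0$.

Fix a small cylinder $U=\{|\pi z|<r_0,\ |\pi^\perp z|<r_0\}$. If $a_0$ is small enough, then $\nu(U)>0$, and by the implicit function theorem the zeros of $\Phi_\nu$ in $U$ form an analytic graph $\Sigma$ over $B^n_{r_0}$. The measure $\nu_{|U}$ is carried by $\Sigma$, and $\nu\ll H^n$. So the functions \eqref{gauss} vanish on a subset of $\Sigma$ of positive $H^n$ measure, and therefore on all of $\Sigma$. By lemma \ref{local}, $\nu$ is a multiple of $H^n$ on a plane inside $U$. The same applies to $\nu_{0,t}$ for every $t\geq1$. Hence $\nu$ is a multiple of $H^n_{|L}$ for an affine plane $L$.

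If $z\notin L$, let $y$ be its projection onto $L$. Choose $P\in\HN$ with $P(z-y)>0$, and $\psi\geq0$ concentrated near $|z-y|$ and positive there. Then $T_P^\psi\nu(z)>0$. So $Z(\nu)=L$, and $0\in L$. The remaining assertions follow by testing $\nu-\sigma$ on $(1-|x|)_+$ and $|\pi^\perp x|(1-|x|)_+$; the upper bound for $\alpha(\nu)$ is clear.
\end{proof}

We will use the following standard estimates; see \cite{T2} and \cite[Chapter 2]{T3}. Let $\Gamma$ be the graph of a $1$-Lipschitz map $\R^n\to\R^{m-n}$. Let $\Omega\in\Od$ with $\|\Omega\|_{C^2}\leq1$, and $T_{\Omega,*}=\sup_\e|T_{\Omega,\e}|$. Then
\begin{equation}\label{cz}
\begin{gathered}
\|T_{\Omega,*}(fH^n_{|\Gamma})\|_{L^2(H^n_{|\Gamma})}\lesssim\|f\|_{L^2(H^n_{|\Gamma})},\\
H^n\{x\in\Gamma:T_{\Omega,*}\beta(x)>\lambda\}\lesssim\|\beta\|/\lambda
\end{gathered}
\end{equation}
for every finite measure $\beta$ in $\R^m$ and every $\lambda>0$.

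Fix a smooth non increasing function $\chi$, equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$. Given smooth functions $A:B^n_6\to\R^{m-n}$ and $\rho:B^n_6\to\R$, put $\gamma(w)=(w,A(w))$ and, for $w\in B^n_4$,
\begin{equation}\label{tau}
\tau_\Omega(w)=\pv\int K_\Omega(\gamma(w)-\gamma(w'))\,\chi(|\gamma(w)-\gamma(w')|)\,\rho(w')\,dw'.
\end{equation}
By smoothness, it does not matter whether the truncation is made in $|w-w'|$ or in $|\gamma(w)-\gamma(w')|$.

\begin{lemma}\label{graph}
Let $0<b<1/8$. Consider a sequence of pairs $(A,\rho)$ as above, with $|\nabla A|+|\rho-1|\leq b$. Suppose that along the sequence $A\to0$ uniformly, $\rho\to1$ weakly in $L^2(B^n_6)$, and $\tau_P\to0$ in measure on $B^n_4$ for every $P\in\HN$. Then
$$\limsup\int_{B^n_3}\bigl(|\nabla A|+|\rho-1|\bigr)^2dw\lesssim b^4.$$
\end{lemma}

\begin{proof}
Multiply $A$ and $f=\rho-1$ by a cutoff supported in $B^n_6$ and equal to $1$ on $B^n_5$. This does not change $\tau_P$ on $B^n_4$, and eventually $\Lip A\leq2b$.

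By lemma \ref{cauchy} there is a vector $P\in(\HN)^m$ which agrees with $x|x|^{N-1}$ to first order on $\R^n$. For $|v|\leq|w|$ we then have
$$K_P(w,v)=\frac{(w,v)}{|w|^{n+1}}+e(w,v),$$
where $e$ is smooth, odd, homogeneous of degree $-n$, and vanishes to second order at $v=0$. The kernels $b^{-2}e(w,2bv)$ and $v/|w|^{n+1}$ have bounded $C^2$ norms on the part of the sphere where $|v|\leq2|w|$. Cut them off smoothly outside $\{|v|\leq|w|\}$ and apply \eqref{cz} on the graph of $A/(2b)$. We find that the operators on $L^2(\R^n)$ with kernels
\begin{equation}\label{two}
e(\gamma(w)-\gamma(w'))\qquad\text{and}\qquad\frac{A(w)-A(w')}{|w-w'|^{n+1}}
\end{equation}
have norms $\lesssim b^2$ and $\lesssim b$, respectively.

Since $A\to0$ uniformly and $f\to0$ weakly, we have, uniformly on $B^n_4$,
$$\tau_P(w)=\pv\int_{B^n_6}\bigl[K_P(\gamma(w)-\gamma(w'))(1+f(w'))-K_P(w-w')\bigr]dw'+o(1).$$
Let $R$ be the classical vector Riesz transform in $\R^n$ and $\Lambda=(-\Delta)^{1/2}$. The bounds for \eqref{two}, together with $\|f\|_2\lesssim b$, yield
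$$\tau_P=(c_1Rf,\ c_2\Lambda A)+g+o(1)\quad\text{on }B^n_4,\qquad\|g\|_2\lesssim b^2,$$
with dimensional constants $c_1,c_2\neq0$. Now $Rf$ and $\Lambda A$ are bounded in $L^4(\R^n)$, and the measure of $\{|\tau_P|>b^2\}$ tends to $0$. Therefore
$$\limsup\bigl(\|Rf\|_{L^2(B^n_4)}+\|\Lambda A\|_{L^2(B^n_4)}\bigr)\lesssim b^2.$$
Finally, $f=-\sum R_iR_if$ and $\partial_iA=-R_i\Lambda A$. Split $R_if$ and $\Lambda A$ into their parts inside and outside $B^n_4$. The inner parts contribute $\lesssim b^2+o(1)$ in $L^2$. The outer parts tend weakly to $0$, and $R_i$ is compact from $L^2(\R^n\setminus B^n_4)$ to $L^2(B^n_3)$, so they contribute $o(1)$ on $B^n_3$.
\end{proof}

\section{Proof of theorem 1}

Suppose that the theorem fails for the neighbourhoods \eqref{nbhd} with $\delta=1/j$, for every $j$. We get measures $\mu^j$ and Borel sets $E_j\subset E(\mu^j,1/j)$ of positive measure. If $s$ is an integer, we may also assume that $\mu^j(E_j\cap\Gamma)=0$ for every $s$-dimensional Lipschitz graph $\Gamma$. Indeed, otherwise countably many such graphs would cover $\mu^j$-almost all of $E(\mu^j,1/j)$. They would then cover $H^s$-almost all of it, because the upper density is positive there \cite[Theorem 6.9]{Ma}.

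Take the admissible sequence given by lemma \ref{extract}. By lemma \ref{limit}, a subsequence converges to a symmetric measure $\nu\neq0$. By lemma \ref{key}, $s=n$ is an integer. This finishes the proof in the non integer case.

By the same lemma, $\nu$ is flat near some $z\in\supp\nu$. By \eqref{full} there are $x_j\in F_j'$ with $x_j\to z$. Replace $\mu_j$ by $(\mu_j)_{x_j,t_j}$, where $t_j\to0$ slowly enough. After multiplying by a constant and choosing suitable orthonormal coordinates, we have an admissible sequence which satisfies \eqref{full} and converges weakly to $\sigma$. We will show that, for large $j$, a part of $F_j'$ of positive $\mu_j$-measure lies on a Lipschitz graph. This will be the desired contradiction.

Fix $0<a<a_0$, small in terms of $m,n,N$. Below, $o(\cdot)$ refers to $j\to\infty$ and is uniform in all points, radii and indices. Put
$$X_j=F_j'\cap\overline B(0,1),\quad G_j=F_j\cap B(0,50),\quad
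\nu_j=\mu_{j|G_j},\quad\beta_j=\mu_{j|B(0,50)\setminus F_j}.$$
By \eqref{full}, lemma \ref{limit} and the equality $Z(\sigma)=\R^n$,
\begin{equation}\label{start}
\mu_j(X_j)\to\sigma(B^n_1),\qquad\|\beta_j\|\to0,\qquad\sup_{y\in G_j}|\pi^\perp y|\to0.
\end{equation}

\medskip\noindent\emph{The stopping scale.}
For $x\in X_j$ define
$$d(x)=\sup\{t\in(0,1]:\ \alpha((\mu_j)_{x,t})\geq a\},$$
with $\sup\emptyset=0$. The quantity $\alpha((\mu_j)_{x,t})$ is continuous in $(x,t)$, so $d$ is upper semicontinuous. By \eqref{start} and the convergence $\mu_j\to\sigma$ we have $\sup_{X_j}d\to0$. Thus, for large $j$, $\alpha((\mu_j)_{x,t})\leq a$ when $d(x)\leq t\leq1$, with equality at $t=d(x)$ if $d(x)>0$.

Let $x_j\in X_j$ and $t_j>0$ with $d(x_j)\leq t_j\leq100$. By lemma \ref{limit}, every limit of $(\mu_j)_{x_j,t_j}$ satisfies the hypotheses of lemma \ref{gap}. So it is flat, and the limit points of the sets $(F_j-x_j)/t_j$ lie on its plane. By compactness we obtain the following. For large $j$, $x\in X_j$ and $t>0$ with $d(x)\leq t\leq100$, there are a constant $c_{x,t}$ and an affine map $A_{x,t}$, whose graph contains $x$, such that
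\begin{equation}\label{size}
|c_{x,t}-1|+|\nabla A_{x,t}|\lesssim a,\qquad\text{with $\approx$ in place of $\lesssim$ if }t=d(x).
\end{equation}
Moreover, $F_j\cap B(x,10t)$ lies within $o(t)$ of this graph. Also, $\mu_j$ and the lift of $c_{x,t}\,\sigma$ to the graph differ by $o(t^{n+1})$ on $1$-Lipschitz functions supported in $B(x,10t)$.

Taking $t=|y-x|$ when this exceeds $d(x)$, we deduce
\begin{equation}\label{cone}
|y-x|\leq\max\bigl(d(x),\,2|\pi y-\pi x|\bigr)\qquad\text{for }x\in X_j,\ y\in G_j.
\end{equation}
Consequently, for $d(x)\leq t\leq10$,
\begin{equation}\label{height}
|\pi^\perp y-A_{x,t}(\pi y)|=o(t)\qquad\text{if }y\in G_j,\ \pi y\in B^n(\pi x,2t),
\end{equation}
and for every Lipschitz function $f$ supported in $B^n(\pi x,2t)$,
\begin{equation}\label{mass}
\int f\circ\pi\,d\nu_j=c_{x,t}\int f\,dw+o(t^{n+1})\Lip f.
\end{equation}
To get \eqref{mass}, cut off $f\circ\pi$ at vertical distance $t$ from the graph, and use \eqref{height} and \eqref{ad3}.

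\medskip\noindent\emph{The approximating graph.}
Choose $\lambda_j>0$ such that $\lambda_j\to0$ and
\begin{equation}\label{floor}
\mu_j\{x\in X_j:0<d(x)<\lambda_j\}\to0.
\end{equation}
The function
$$D(w)=\lambda_j+\inf_{x\in X_j}\bigl(|w-\pi x|+d(x)\bigr),\qquad w\in\R^n,$$
is positive and $1$-Lipschitz, and $D(w)\leq|w|+o(1)$. Take a Whitney covering of $\R^n$ by balls $W_i=B^n(w_i,\ell_i)$, with $\ell_i=D(w_i)/10$ and bounded overlap. Take also a smooth partition of unity $\vp_i\geq0$ with
$$\supp\vp_i\subset W_i,\qquad|\nabla^p\vp_i|\lesssim\ell_i^{-p}\ \ (p\leq2),\qquad\int\vp_i\approx\ell_i^n.$$
We keep only the finitely many balls which meet $B^n_8$. For them $D(w_i)\leq10$. Choose $x_i\in X_j$ with $|w_i-\pi x_i|+d(x_i)\leq D(w_i)$, and set
$$A_i=A_{x_i,D(w_i)},\qquad c_i=\frac{\int\vp_i\circ\pi\,d\nu_j}{\int\vp_i\,dw}.$$

Estimates \eqref{height} and \eqref{mass} for the pair $(x_i,D(w_i))$ apply over $3W_i$. They show that $c_i=c_{x_i,D(w_i)}+o(1)$, and that every point of $2W_i$ is within $o(\ell_i)$ of $\pi(G_j)$. If $W_i$ meets $W_k$, then $\ell_i\approx\ell_k$ and $2W_i\cap2W_k$ contains a ball of comparable radius. The same two estimates then give $|c_i-c_k|=o(1)$, and $|A_i-A_k|=o(\ell_i)$ on $3W_i$.

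On $B^n_8$ define
$$A=\sum_i\vp_iA_i,\qquad\rho=\sum_ic_i\vp_i,\qquad\gamma(w)=(w,A(w)).$$
From \eqref{size} and the preceding comparisons,
\begin{equation}\label{reg}
|\nabla A|+|\rho-1|\lesssim a,\qquad|\nabla^2A|+|\nabla\rho|=o(1/D).
\end{equation}
Further, for each $w\in B^n_8$ there is a point $y(w)\in G_j$ with
\begin{equation}\label{near}
|y(w)-\gamma(w)|=o(D(w)).
\end{equation}
In particular $A\to0$ uniformly, by \eqref{start}.

If $W_i$ meets $B^n_6$, then $W_i\subset B^n_8$, and we consider the signed measure
$$\eta_i=(\vp_i\circ\pi)\,\nu_j-\gamma_*(c_i\vp_i\,dw).$$
Over $B^n_6$ we have $\sum_i\eta_i=\nu_j-\gamma_*(\rho\,dw)$. Each $\eta_i$ has total mass zero and is carried by the convex set
$$Q_i=\{y:\ \pi y\in W_i,\ |\pi^\perp y-A_i(\pi y)|\leq\ell_i\}.$$
For Lipschitz $f$ we have
\begin{equation}\label{pieces}
\Bigl|\int f\,d\eta_i\Bigr|\leq o(\ell_i^{n+1})\,\Lip(f_{|Q_i}).
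\end{equation}
Indeed, subtract a constant from $f$ so that it vanishes at a point of $Q_i$. Move both measures vertically onto the graph of $A_i$, a displacement of size $o(\ell_i)$, and then apply \eqref{mass}. Since $\sum\ell_i^n\lesssim1$, it follows from \eqref{pieces} that $\rho\to1$ weakly in $L^2(B^n_6)$.

\medskip\noindent\emph{The singular integrals on the graph.}
Let $\tau_\Omega$ be as in \eqref{tau}, with $\|\Omega\|_{C^2}\lesssim1$. Fix $w\in B^n_4$, and put
$$\ell=D(w)/100,\qquad\psi(t)=\chi(t)-\chi(t/\ell),\qquad k(x)=K_\Omega(x)\,\psi(|x|).$$
Then $\psi\in\Psi(2)$ and $|\nabla k(x)|\lesssim(|x|+D(w))^{-n-1}$. We compare $\tau_\Omega(w)$ with $T^\psi_\Omega\mu_j(y(w))$ in four steps.
\begin{itemize}
\item[(a)] The part of $\tau_\Omega(w)$ with kernel $K_\Omega(x)\chi(|x|/\ell)$ is $o(1)$. Indeed, it vanishes by oddness if $\gamma$ is replaced by its linearization at $w$ and $\rho$ by $\rho(w)$. By \eqref{reg}, this replacement changes the integrand by $o(1)\,\ell^{-1}|w-w'|^{1-n}$.

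\item[(b)] In the remaining part we replace $\gamma_*(\rho\,dw)$ by $\nu_j$. For $y\in Q_i$ we have $|\gamma(w)-y|+D(w)\gtrsim|w-w_i|+\ell_i$, because $D$ is $1$-Lipschitz. By \eqref{pieces} the error is at most $o(1)\,h_j(w)$, where
$$h_j(w)=\sum_i\frac{\ell_i^{n+1}}{(|w-w_i|+\ell_i)^{n+1}},\qquad\|h_j\|_{L^1(\R^n)}\lesssim\sum_i\ell_i^n\lesssim1.$$

\item[(c)] We replace $\nu_j$ by $\mu_j$. By \eqref{smooth} the error is at most $2\,T_{\Omega,*}\beta_j(\gamma(w))$.

\item[(d)] We replace $\gamma(w)$ by $y(w)$. By \eqref{near} and \eqref{ad1} the error is $o(1)$.
\end{itemize}
Altogether,
\begin{equation}\label{compare}
|\tau_\Omega(w)-T^\psi_\Omega\mu_j(y(w))|\leq o(1)\,(1+h_j(w))+2\,T_{\Omega,*}\beta_j(\gamma(w)).
\end{equation}

We use \eqref{compare} for $\Omega=P_i$ and for $\Omega=Y_l$, and apply \eqref{ad2} at the point $y(w)\in F_j$. This gives, on $B^n_4$,
\begin{multline*}
|\tau_{P_i}|\leq o(1)\Bigl(1+h_j+\sum_ll^{-4}|\tau_{Y_l}|\Bigr)\\
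+2\,(T_{P_i,*}\beta_j)\circ\gamma+\sum_ll^{-4}\,(T_{Y_l,*}\beta_j)\circ\gamma.
\end{multline*}
Extend $A$ to a $1$-Lipschitz map on $\R^n$. By \eqref{cz}, $\|\tau_{Y_l}\|_{L^2(B^n_4)}\lesssim1$, so the first term tends to $0$ in $L^1(B^n_4)$. Also by \eqref{cz}, the set where $(T_{Y_l,*}\beta_j)\circ\gamma>l^2\lambda$ for some $l$ has measure $\lesssim\|\beta_j\|/\lambda$, and a similar bound holds for $P_i$. Since $\|\beta_j\|\to0$, we conclude that $\tau_P\to0$ in measure on $B^n_4$ for every $P\in\HN$. Now lemma \ref{graph}, with $b\approx a$, yields
\begin{equation}\label{small}
\int_{B^n_3}\bigl(|\nabla A|+|\rho-1|\bigr)^2dw\lesssim a^4+o(1).
\end{equation}

\medskip\noindent\emph{Most points never stop.}
Let $x\in X_j$ with $t=d(x)\geq\lambda_j$, and let $B_x=B^n(\pi x,t)$. On $B_x$ we have $D\leq3t$. By \eqref{near} and \eqref{height}, $|A-A_{x,t}|=o(t)$ there. By the divergence theorem, the mean of $\nabla A$ on $B_x$ is $\nabla A_{x,t}+o(1)$. Next take $f(w)=(t-|w-\pi x|)_+$. The balls $W_i$ which meet $B_x$ satisfy $\sum\ell_i^{n+1}\lesssim t^{n+1}$. So \eqref{pieces} and \eqref{mass} give
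$$\int f\rho\,dw=(c_{x,t}+o(1))\int f\,dw.$$
By the lower bound in \eqref{size}, for large $j$ we obtain
$$\int_{B_x}\bigl(|\nabla A|+|\rho-1|\bigr)^2dw\gtrsim a^2\,d(x)^n.$$

Choose a disjoint family of the balls $B_x$ such that the balls $5B_x$ cover all of them. By \eqref{mass} at scale $5d(x)$ we have $\nu_j(\pi^{-1}(5B_x))\lesssim d(x)^n$. Hence, by \eqref{small},
$$\mu_j\{x\in X_j:d(x)\geq\lambda_j\}\lesssim a^{-2}\int_{B^n_3}\bigl(|\nabla A|+|\rho-1|\bigr)^2dw\lesssim a^2+o(1).$$
If $a$ is small enough, \eqref{start} and \eqref{floor} show that $\{x\in X_j:d(x)=0\}$ has positive $\mu_j$-measure for large $j$. By \eqref{cone}, any two points of this set satisfy $|y-x|\leq2|\pi y-\pi x|$. So the set lies on a Lipschitz graph, and the theorem is proved. \qed

\begin{proof}[Proof of corollary \ref{finite}]
Choose $N$, necessarily odd, such that the component of $\Omega$ in $\HN$ is not zero. This component is an integral of the functions $\Omega\circ g$ against a multiple of a character of $SO(m)$, so it belongs to their closed span in $\Od$. Since $\HN$ is an irreducible real representation of $SO(m)$, this closed span contains $\HN$. Therefore the span of finitely many $\Omega\circ g_1,\dots,\Omega\circ g_q$ meets every $\mathcal U_i$, and theorem \ref{main} applies. The converse is the result from \cite{Mas} recalled in the introduction.
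\end{proof}

\begin{proof}[Proof of corollary \ref{analytic}]
Let $N$ be as in the previous proof. Let $\mathcal V(x)\subset\Od$ be the linear space of functions whose principal value exists at $x$. By theorem \ref{main}, for $\mu$-almost every $x$ the closure of $\mathcal V(x)$ does not contain $\HN$, and so it misses some $\Omega\circ g_0$. By the Hahn--Banach theorem there is a distribution $u$ on the sphere which vanishes on $\mathcal V(x)$ but not on $\Omega\circ g_0$. The function $g\mapsto\langle u,\Omega\circ g\rangle$ is real analytic and non zero, and it vanishes whenever $\Omega\circ g\in\mathcal V(x)$. Its zero set has Haar measure zero, because $SO(m)$ is connected. The last assertion follows from Fubini's theorem.
\end{proof}

\end{document}
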